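\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{center}
\Large \bf Birationally superrigid subvarieties\\ of homogeneous spaces
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.5cm}

\begin{quote}
{\small We prove that a general Fano hypersurface of index one in the Grassmannian $G(k,N)$, where $N\geq 50$ and $k$ is arbitrary, is birationally superrigid. The result extends to all rational homogeneous spaces of Picard number one and large dimension other than Lagrangian Grassmannians, and to complete intersections of small codimension with equations of degree at least 3. We also prove superrigidity of the variety of lines on a general hypersurface of degree at least 22, whenever that variety is Fano of index one.

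Bibliography: 25 titles.}
\end{quote}
\vspace{0.5cm}

\noindent {\bf 1. Statement of the results and plan of the proof.}
We work over $\CC$. A smooth Fano variety $X$ with $\Pic X=\ZZ K_X$ is {\it birationally superrigid} if every birational map from $X$ to the total space of a Mori fibre space is an isomorphism. Such a variety is non-rational, and $\mathop{\rm Bir}X=\mathop{\rm Aut}X$. Pukhlikov conjectured that the conditions $\Pic X=\ZZ K_X$ and $\dim X\geq 5$ imply superrigidity \cite[Conjecture 5.1]{P04}. Many complete intersections in ordinary and weighted projective spaces confirm the conjecture, but outside that class it can fail \cite{Cas}. We establish it for general members of two other classical series of Fano varieties.

Let $Y=G/P$ be a rational homogeneous space with $\Pic Y=\ZZ H$, where $H$ is ample and $K_Y=-\iota H$. Let $X\subset Y$ be a smooth complete intersection of divisors from the systems $|d_1H|,\dots,|d_cH|$, where
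$$
d_1+\dots+d_c=\iota-1,\qquad d_i\geq 3 .
$$
Then $K_X=-H$, and $\Pic X=\ZZ H$ as soon as $\dim X\geq 3$. Below, ``general'' refers to a non-empty Zariski open subset of the parameter space, and ``very general'' to a countable intersection of such subsets.\vspace{0.1cm}

{\bf Theorem 1.} {\it Assume that either

{\rm (i)} $Y=G(k,N)$ and $N\geq 50c$, or

{\rm (ii)} $Y$ is not a Lagrangian Grassmannian and $\iota\geq 700c$.

\noindent Then a general complete intersection $X\subset Y$ as above is birationally superrigid.}\vspace{0.1cm}

{\bf Theorem 2.} {\it Let $V\subset\PP^n$ be a general complete intersection of degrees $\delta_1,\dots,\delta_s\geq 22$, where $n=\sum\binom{\delta_i+1}{2}$. Then the variety $X$ of lines on $V$ is a smooth Fano variety with $\Pic X=\ZZ K_X$, and it is birationally superrigid.}\vspace{0.1cm}

In both theorems $X$ is swept out by ordinary projective complete intersections, which as a rule are not Fano. We bound the singularities of divisors on these subvarieties and deduce that a maximal singularity would have to spread along them until it fills $X$.

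To make this precise, fix a tuple $\underline d=(d_1,\dots,d_c)$ of integers $d_i\geq 2$, with no condition on their sum, and an integer $m\geq r$, where
$$
r=r(\underline d)=\sum_{i=1}^c\left(4+\left\lceil 2\sqrt{d_i-2}\,\right\rceil\right).
$$
For a point $o\in\PP^m$ let ${\cal P}_m$ be the vector space of tuples $f=(f_1,\dots,f_c)$ of forms of degrees $d_1,\dots,d_c$ vanishing at $o$. Let $\Phi(f)\subset\PP^m$ be the scheme of zeros of $f$.\vspace{0.1cm}

{\bf Definition 1.} Let $e\geq 1$ be an integer. For $f\in{\cal P}_r$ the scheme $\Psi=\Phi(f)\subset\PP^r$ is {\it $e$-good} at $o$ if it is integral of codimension $c$, normal at $o$, and the pair $(\Psi,\frac1eD)$ is log canonical at $o$ for every $D\in|{\cal O}_\Psi(e)|$. For $f\in{\cal P}_m$ the scheme $\Phi(f)\subset\PP^m$ is {\it $e$-regular} at $o$ if its section by some $r$-plane through $o$ is $e$-good at $o$.\vspace{0.1cm}

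The point $o$ is allowed to be singular on $\Phi(f)$.\vspace{0.1cm}

{\bf Theorem 3.} {\it For every $e\geq 1$, the tuples $f$ such that $\Phi(f)$ is not $e$-regular at $o$ form a closed subset of ${\cal P}_m$ of codimension at least}
$$
\beta=\binom{m-r+2}{2}.
$$

{\bf Definition 2.} Let $X$ be a smooth projective variety with an ample class $H$. A {\it regular covering family} on $X$ is a pair of surjective morphisms $p\colon I\to X$ and $q\colon I\to B$ of smooth irreducible projective varieties with the following properties, for some $\underline d$ and some $m\geq r+c$.

(F1) The morphism $p$ is smooth and has connected fibres.

(F2) The variety $I$ is a subscheme of a Zariski locally trivial $\PP^m$-bundle over $B$, given locally over $B$ by forms of degrees $d_1,\dots,d_c$. Every fibre $\Phi_b=q^{-1}(b)$ has dimension $m-c$ and is embedded in $X$ by $p$, and $p^*H|_{\Phi_b}={\cal O}(1)$.

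(F3) For every $e\geq 1$ and every $x\in X$ there is a point $o\in p^{-1}(x)$ at which $\Phi_{q(o)}$ is $e$-regular.\vspace{0.1cm}

{\bf Proposition 1.} {\it In the situations of Theorems 1 and 2, a very general $X$ satisfies $K_X=-H$ and $\Pic X=\ZZ H$, and it carries a regular covering family. (In Theorem 2, $H$ is the Pl\"ucker class.)}\vspace{0.1cm}

{\bf Theorem 4.} {\it If $\Pic X=\ZZ H$ and $X$ carries a regular covering family, then the pair $(X,\frac1eD)$ is canonical for every $e\geq 1$ and every $D\in|eH|$.}\vspace{0.1cm}

For $H=-K_X$ the conclusion of Theorem 4 says that $X$ is {\it divisorially canonical} in the sense of \cite{P05}.\vspace{0.1cm}

{\bf Proposition 2.} {\it Consider a smooth projective family, over an irreducible base, of Fano varieties whose Picard group is generated by the canonical class. If a very general member is divisorially canonical, then a general member is birationally superrigid.}\vspace{0.1cm}

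{\bf Proof of Theorems 1 and 2.} A very general $X$ is divisorially canonical by Proposition 1 and Theorem 4. Since $\Pic X=H^2(X,\ZZ)$ for Fano manifolds, the equality $\Pic X=\ZZ K_X$ holds throughout the smooth family. Now apply Proposition 2. Q.E.D.\vspace{0.1cm}

Theorem 3 is proved in Sec.~2, and Proposition 1 is derived from it in Sec.~3. Theorem 4 is proved in Sec.~4 and Proposition 2 in Sec.~5.\vspace{0.1cm}

{\bf Remark 1.} (i) For hypersurfaces and complete intersections in projective space, superrigidity was studied in \cite{IM,P98,P01,dF,Suz,Zh}, among many other papers. In particular, \cite{Zh} contains the cases of Theorem 1 in which $Y$ is a projective space or a quadric. Singular rigid Fano three-folds that are not complete intersections appear in \cite{AO}. To our knowledge, however, all {\it smooth} superrigid Fano varieties in the literature are weighted complete intersections. For $Y=G(k,N)$ with $2\leq k\leq N-2$, the varieties of Theorem 1 have $b_4=2$ and so are not of that kind. Their degree can also be very large. For a hypersurface of dimension $n$ in $G(k,2k)$ it is $n^{n/2+o(n)}$, whereas an index one complete intersection of dimension $n$ in projective space has degree at most $2^n$.

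(ii) Some restriction on the type of $X$ is necessary. For even $N\geq 6$, general linear sections of $G(2,N)$ of index one are birational to Pfaffian hypersurfaces of low degree \cite{BCV}, and hence are not rigid. We do not claim that our constants are optimal. Lagrangian Grassmannians are left open, because they contain no linear spaces of dimension greater than one. The question of whether {\it every} smooth member of our families is superrigid is also left open.

(iii) Theorem 4 builds on two known techniques. Hwang \cite{Hw} bounded log canonical thresholds on Grassmannians themselves by a product theorem. Blowing up the base of a fibration and then restricting to a fibre is Pukhlikov's method from \cite{P05,P15}.

(iv) Admitting quadratic singularities, so that the set of bad equations has quadratic codimension, is an idea of Eckl and Pukhlikov \cite{EP}. In Theorem 3 the most singular stratum is the only one that needs to be examined. We treat it by means of one toric example; toric degenerations were used in a similar spirit for Seshadri constants in \cite{Ito}. The principle that a condition imposed on all linear sections has high codimension occurs, in other forms, in \cite{Dr,RY}.\vspace{0.3cm}


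\noindent {\bf 2. The set of non-regular tuples.} In this section we prove Theorem 3. Two standard facts will be used.

{\it Inversion of adjunction.} Let $W$ be a variety which is locally a complete intersection. Let $g_1,\dots,g_s$ be a regular sequence at $o\in W$ whose scheme of zeros $W'$ is normal at $o$. Let $\Delta$ be an effective $\QQ$-Cartier divisor whose support does not contain $W'$ near $o$. Then $W$ and all the intermediate intersections are normal at $o$, and applying \cite{Kaw} $s$ times gives
\begin{equation}\label{ia}
\Big(W,\Delta+\sum\dv g_j\Big)\mbox{ is lc at }o\quad\Longleftrightarrow\quad (W',\Delta|_{W'})\mbox{ is lc at }o .
\end{equation}
Here and below lc stands for log canonical.

{\it Semicontinuity.} In an algebraic family of non-zero polynomials, the log canonical threshold at the origin is lower semicontinuous in the Zariski topology \cite[Sec.~9.5.D]{Laz}.\vspace{0.1cm}

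{\bf Lemma 1.} {\it The set ${\cal G}_e\subset{\cal P}_r$ of tuples defining $e$-good schemes is open.}\vspace{0.1cm}

{\bf Proof.} Complete intersections of codimension $c$ form a flat projective family. Hence the tuples for which $\Psi=\Phi(f)$ is integral of codimension $c$ and normal at $o$ form an open set ${\cal U}$. The spaces $H^0(\Psi,{\cal O}(e))$ form a vector bundle on ${\cal U}$, a quotient of the trivial bundle of forms $g$ of degree $e$. By (\ref{ia}), the pair $(\Psi,\frac1e\dv g|_\Psi)$ is lc at $o$ if and only if the threshold of $gf_1^e\cdots f_c^e$ at $o$ is at least $1/e$. By semicontinuity this fails on a closed subset of the projectivized bundle. The image of that subset in ${\cal U}$ is closed and equals ${\cal U}\setminus{\cal G}_e$. Q.E.D.\vspace{0.1cm}

Choose affine coordinates with the origin at $o$. Let ${\cal Q}_m\subset{\cal P}_m$ be the subspace of tuples in which no $f_i$ has a linear term.\vspace{0.1cm}

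{\bf Lemma 2.} {\it There is a tuple in ${\cal Q}_r$ which belongs to ${\cal G}_e$ for all $e$.}\vspace{0.1cm}

{\bf Proof.} We begin with an observation. If a non-zero polynomial $g$ on ${\mathbb A}^l$ has degree at most $e$ in each variable separately, then $({\mathbb A}^l,\frac1e\dv g)$ is lc. The hypothesis is preserved by translations, so it is enough to look at the origin. A general one-parameter group of diagonal matrices degenerates $g$, up to scalars, to one of its monomials. The exponents of that monomial are at most $e$, so its threshold is at least $1/e$, and semicontinuity applies.

Next consider a single degree $d\geq 2$. Write $\lceil 2\sqrt{d-2}\,\rceil=a+b$ with $b\leq a\leq b+1$, so that $b\leq d-2\leq ab$. Take the affine space with coordinates
$$
x_1,x_2,x_3,x_4,\quad u_1,\dots,u_a,\quad w_1,\dots,w_b,
$$
and mark the point at which all $x_i=0$ and all $u_i=w_j=1$. Choose square-free monomials $\mu_1,\dots,\mu_b$ in the variables $u_i$ with $\sum\deg\mu_j=d-2$, and set
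$$
h_d=x_1x_2\,\mu_1\cdots\mu_b-x_3x_4\,w_1\cdots w_b .
$$
This polynomial has degree $d$ and multiplicity 2 at the marked point. It is irreducible, being linear in $x_1$ with coprime coefficients.

Near the marked point we may replace the coordinates $w_j$ and $x_1$ by $v_j=w_j/\mu_j$ and $x_1'=x_1/(v_1\cdots v_b)$. The equation becomes $x_1'x_2=x_3x_4$. So the germ of $\{h_d=0\}$ has a small resolution, covered by the two charts $\sigma_1=1$ and $\sigma_2=1$ of the parametrization
$$
x_1=\sigma_1\tau_1v_1\cdots v_b,\quad x_2=\sigma_2\tau_2,\quad x_3=\sigma_1\tau_2,\quad x_4=\sigma_2\tau_1,\quad w_j=\mu_jv_j .
$$
On either chart, each of the original coordinates $x_i,u_i,w_j$ is a square-free monomial in the coordinates of the chart.

Now take $f_i=h_{d_i}$, $i=1,\dots,c$, in disjoint groups of variables. The total number of variables is $r$. Let $o$ be the product of the marked points. The affine part of $\Psi=\Phi(f)\subset\PP^r$ is a product of integral hypersurfaces. The top degree forms of the $f_i$ involve disjoint variables and so form a regular sequence. Hence $\Psi$ is a complete intersection with no component at infinity, and therefore it is integral. It is normal at $o$, and the product of the small resolutions is a crepant resolution of its germ at $o$.

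A divisor $D\in|{\cal O}_\Psi(e)|$ is given by a polynomial of degree at most $e$. On every product chart this polynomial becomes a non-zero polynomial of degree at most $e$ in each variable. By the initial observation, $(\Psi,\frac1eD)$ is lc at $o$. Q.E.D.\vspace{0.1cm}

{\bf Proof of Theorem 3.} Let ${\cal N}\subset{\cal P}_m$ be the set of tuples that are not $e$-regular. It is the intersection, over all $r$-planes through $o$, of the preimages of ${\cal P}_r\setminus{\cal G}_e$. So it is closed by Lemma 1. It is also a cone, so each of its components meets the linear subspace ${\cal Q}_m$, and
$$
\mathop{\rm codim}({\cal N}\subset{\cal P}_m)\geq\mathop{\rm codim}({\cal N}\cap{\cal Q}_m\subset{\cal Q}_m).
$$
Let ${\cal N}_0$ be an irreducible component of ${\cal N}\cap{\cal Q}_m$. Identifying the affine chart with $\CC^m$, we have
$$
{\cal Q}_m^*=\bigoplus_{i=1}^c\bigoplus_{j=2}^{d_i}S^j\CC^m .
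$$
Let $\Lambda\subset{\cal Q}_m^*$ be the conormal space of ${\cal N}_0$ at a smooth point. We must show that $\dim\Lambda\geq\beta$.

Let $L\subset\CC^m$ be any $r$-dimensional subspace. By Lemmas 1 and 2, restriction to $L$ maps ${\cal N}_0$ into a proper closed subset of ${\cal Q}_r$. So the differential of this map at the chosen smooth point is not surjective. This means that
\begin{equation}\label{meet}
\Lambda\cap\bigoplus_{i,j}S^jL\neq 0\quad\mbox{for every $r$-dimensional }L\subset\CC^m .
\end{equation}
The subspaces of a given dimension satisfying (\ref{meet}) form a closed subset of a Grassmannian. This subset is invariant under $GL_m$ and under the torus that rescales the summands of ${\cal Q}_m^*$. By the Borel fixed point theorem we may assume that $\Lambda$ is stable under that torus and under the upper triangular matrices.

Then $\Lambda=\bigoplus\Lambda_{ij}$, where $\Lambda_{ij}\subset S^j\CC^m$ is spanned by monomials in the basis vectors $\varepsilon_1,\dots,\varepsilon_m$. A monomial stays in $\Lambda_{ij}$ when one of its factors is replaced by a basis vector with a smaller index. Apply (\ref{meet}) to $L=\langle\varepsilon_{m-r+1},\dots,\varepsilon_m\rangle$. Some $\Lambda_{ij}$ contains a monomial in these vectors, and hence contains all monomials of degree $j$ in $\varepsilon_1,\dots,\varepsilon_{m-r+1}$. Since $j\geq 2$,
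$$
\dim\Lambda\geq\binom{m-r+j}{j}\geq\beta .
$$
Theorem 3 is proved. Q.E.D.\vspace{0.1cm}

Regularity will be used through the following consequences.\vspace{0.1cm}

{\bf Lemma 3.} {\it Let $\Phi\subset\PP^m$ be $e$-regular at $o$. Then $\Phi$ is integral of codimension $c$ and normal at $o$. For every $D\in|{\cal O}_\Phi(e)|$ the pair $(\Phi,\frac1eD)$ is lc at $o$, and every divisor over $\Phi$ with centre $o$ has log discrepancy at least $m-r$ with respect to this pair.}\vspace{0.1cm}

{\bf Proof.} By Lemma 1, $\Phi\cap L$ is $e$-good for a general $r$-plane $L\ni o$. The forms $f_i$ and the linear equations $l_1,\dots,l_{m-r}$ of $L$ form a regular sequence. A graded ring whose quotient by a regular sequence of linear forms is a domain is itself a domain. Thus $\Phi$ is integral of codimension $c$, and it is normal at $o$ because $\Phi\cap L$ is.

The sections $\Phi\cap L$ sweep out $\Phi$, so a general one is not contained in $D$. By (\ref{ia}) the pair $(\Phi,\frac1eD+\sum\dv l_j)$ is lc at $o$. Finally, each $l_j$ has order at least 1 along any divisor with centre $o$. Q.E.D.\vspace{0.3cm}


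\noindent {\bf 3. Construction of the covering families.} Here we prove Proposition 1.\vspace{0.1cm}

{\bf Complete intersections in $Y$.} Embed $Y$ by the system $|H|$. We call linear subspaces of $Y$ through a point $x$ {\it independent} if their tangent spaces form a direct sum in $T_xY$.\vspace{0.1cm}

{\bf Lemma 4.} {\it Under the assumptions of Theorem 1 there is a $G$-equivariant family of $m$-planes $\Pi_b\subset Y$, parametrized by a flag variety $B$ of $G$, such that every point of $Y$ lies on $t$ independent planes of the family and}
\begin{equation}\label{num}
m\geq r+c,\qquad t\beta\geq\dim Y,\qquad \binom{m-c+4}{3}>\dim B .
\end{equation}

{\bf Proof.} The Cauchy--Schwarz inequality gives $r\leq 5c+2\sqrt{c\iota}$. In all cases we will have $m\geq 25c$, so that $\binom{m-c+4}{3}>m^3/7$. Subscripts of vector spaces denote their dimensions.\vspace{0.1cm}

\noindent{\it Case 1.} $Y=G(k,N)$, so that $\iota=N$. We may assume $k\leq N/2$. Take the planes $\{U\,|\,U\supset W_{k-1}\}$, of dimension $m=N-k\geq N/2\geq 25c$. The coordinate hyperplanes of a basis of $U$ give $t=k$ independent planes through $U$. We have $r\leq 0.383N\leq 0.77m$, so $m-r\geq 0.23m\geq c$. As $m\geq 25$,
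$$
\beta\geq\tfrac12(0.23m+2)(0.23m+1)\geq m .
$$
Since $\dim Y=km$ and $\dim B=(k-1)(m+1)<m^2$, the inequalities (\ref{num}) hold.\vspace{0.1cm}

In the remaining cases $\iota\geq 700c$, which excludes the exceptional groups. So $Y$ parametrizes isotropic $k$-dimensional subspaces $U\subset\CC^N$ for a non-degenerate symmetric or alternating form. Set $\nu=\lfloor N/2\rfloor$. Lagrangian Grassmannians are excluded, and the spinor varieties of types $B$ and $D$ coincide. Thus either $Y$ is a spinor variety of type $D_\nu$, or $k\leq\nu-1$ (and $k\leq\nu-2$ in type $D_\nu$). In the second situation
$$
\iota=N-k\pm1,\qquad \dim Y=k(N-2k)+\tfrac12k(k\pm1),
$$
with the plus sign for an alternating form. All subspaces $W_j$ below are isotropic.\vspace{0.1cm}

\noindent{\it Case 2.} $k\leq\nu/2$. Take the planes $\{U\,|\,W_{k-1}\subset U\subset W_\nu\}$, with $W_\nu$ in a fixed connected family. Here $m=\nu-k$. Fixing $W_\nu\supset U$, we get $t=k$ as in Case 1.\vspace{0.1cm}

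\noindent{\it Case 3.} $\nu/2<k<\nu$. Take the planes $\{U\,|\,U\subset W_{k+1}\}$. Here $m=k$, and the tangent space at $U$ is $\mathop{\rm Hom}(U,W_{k+1}/U)$. Isotropic vectors span $U^\perp/U$, so we may take $t=N-2k\geq 2$.\vspace{0.1cm}

\noindent{\it Case 4.} $Y$ is the spinor variety of type $D_\nu$, with $\iota=2\nu-2$ and $\dim Y=\binom\nu2$. For $W_1\subset W_\nu$, with $W_\nu$ in the opposite family, take the plane
$$
\{U\,|\,W_1\subset U,\ \dim (U\cap W_\nu)=\nu-1\}
$$
of dimension $m=\nu-2$. Its tangent space in $T_UY=\wedge^2U^*$ is $\varphi\wedge\mathop{\rm Ann}W_1$, where $\ker\varphi=U\cap W_\nu$. For a basis $\varphi_1,\dots,\varphi_\nu$ of $U^*$, both $\langle\varphi_1\wedge\varphi_j\rangle_{j\geq 3}$ and $\langle\varphi_2\wedge\varphi_j\rangle_{j\geq 3}$ arise in this way. So we may take $t=2$.\vspace{0.1cm}

In Cases 2--4 we have $\nu\leq 2m$ and $\iota\leq 3m+1$. Consequently $m\geq 233$, $m\geq 25c$ and $r\leq 0.0828\,\iota\leq m/4$. This gives the first inequality in (\ref{num}) and the bound $\beta>\frac9{32}m^2$. The third inequality holds because $\dim B\leq\nu^2\leq 4m^2$. For the second, in Case 2 we have $\dim Y\leq kN\leq t(4m+1)\leq t\beta$. In Cases 3 and 4,
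$$
\dim Y-tm\leq\tfrac12m(m+1)\leq\tfrac9{16}m^2-2m\leq t(\beta-m).
$$
Q.E.D.\vspace{0.1cm}

Let $J=\{(y,b)\,|\,y\in\Pi_b\}$, a $\PP^m$-bundle over $B$. The projection $J\to Y$ is equivariant, hence smooth. Its fibres are connected, since $J$ is connected and $Y$ is simply connected. For a smooth complete intersection $X$ set $I=J\times_YX$, with the projections $p$ and $q$. Then (F1) holds and $\Phi_b=X\cap\Pi_b$. Let ${\cal S}=\bigoplus H^0(Y,d_iH)$ be the space of equations of $X$.

For (F2) only the dimension of the fibres needs checking, and we use the projection method of \cite{P98}. Fix $b$. The restrictions $f_1,\dots,f_c$ of the equations to $\Pi_b$ are arbitrary forms. If $\dim\Phi_b>m-c$, then for some $i$ the forms $f_1,\dots,f_{i-1}$ cut out a set of pure dimension $m-i+1$, and $f_i$ vanishes on one of its components. Project that component finitely and linearly onto $\PP^{m-i+1}$. No non-zero form pulled back from $\PP^{m-i+1}$ vanishes on it. So we get at least
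$$
\binom{m-i+1+d_i}{d_i}\geq\binom{m-c+4}{3}>\dim B
$$
conditions on $f_i$. Hence for a general $X$ all fibres have dimension $m-c$.

For (F3) fix $e$, a point $x\in Y$ and independent planes $\Pi_1,\dots,\Pi_t$ through $x$. Let ${\cal S}_x\subset{\cal S}$ be the subspace, of codimension $c$, of tuples vanishing at $x$. We claim that restriction to these planes gives a surjection
$$
{\cal S}_x\to{\cal P}_m\times\dots\times{\cal P}_m\qquad(t\mbox{ factors}).
$$
Indeed, in suitable affine coordinates centred at $x$ on the ambient projective space, the $\Pi_j$ are coordinate subspaces with disjoint groups of variables. Polynomials on them without constant terms are simultaneously extended by their sum.

By Theorem 3, the tuples for which none of the $X\cap\Pi_j$ is $e$-regular at $x$ have codimension at least $c+t\beta>\dim Y$ in ${\cal S}$. Letting $x$ vary, we see that a general $X$ satisfies (F3) for the given $e$. A very general $X$ satisfies it for all $e$.\vspace{0.1cm}

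{\bf Varieties of lines.} For a general $V$ the scheme $X\subset G(2,n+1)$ is the zero locus of a general section of the globally generated bundle $\bigoplus S^{\delta_i}{\cal T}^*$, where ${\cal T}$ is the tautological bundle. So it is smooth, and by adjunction
$$
K_X=\Big(\sum\tbinom{\delta_i+1}{2}-n-1\Big)H=-H .
$$
Put $B=V$ and $I=\{(v,\ell)\,|\,v\in\ell\subset V\}$. Then $p\colon I\to X$ is a $\PP^1$-bundle, and $I$ lies in the $\PP^m$-bundle of tangent directions to $V$, where $m=n-s-1$.

In affine coordinates centred at $v$, write the $i$-th equation of $V$ as a sum $g_{i,1}+\dots+g_{i,\delta_i}$ of homogeneous components. The fibre $\Phi_v$ is cut out by the forms $g_{i,j}$, $j\geq 2$, in $\PP^m=\{g_{1,1}=\dots=g_{s,1}=0\}$. Thus $\underline d$ is the union of the tuples $(2,3,\dots,\delta_i)$, and $c=\sum(\delta_i-1)$. Set
$$
\gamma(\delta)=\tbinom{\delta+1}{2}-2-r(2,3,\dots,\delta).
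$$
One computes $\gamma(22)=251-214=37$, and for $\delta\geq 22$
$$
\gamma(\delta+1)-\gamma(\delta)=\delta-3-\lceil2\sqrt{\delta-1}\,\rceil\geq 2 .
$$
Hence $\gamma(\delta)\geq\frac32\delta$ for $\delta\geq 22$, and $m-r=s-1+\sum\gamma(\delta_i)\geq\frac32\sum\delta_i$. In particular $m\geq r+c$ and $\beta>\sum\delta_i^2$.

The flags $v\in\ell$ in $\PP^n$ depend on $2n-1$ parameters, and the inclusion $\ell\subset V$ imposes $\sum(\delta_i+1)$ linear conditions. Fix a flag and linearly independent forms $g_{i,1}$ vanishing on $\ell$. The other components $g_{i,j}$ then restrict to an arbitrary element of ${\cal P}_m$, where $o$ is the direction of $\ell$. By Theorem 3, failure of $e$-regularity imposes at least $\beta$ further conditions. Since
$$
2n-1-\sum(\delta_i+1)<\sum\delta_i^2<\beta,
$$
for a very general $V$ all fibres of $q$ are $e$-regular at all their points, for all $e$. The fibres are non-empty as $m>c$, and by Lemma 3 they are integral of dimension $m-c$. So $I$ and $X$ are irreducible, and (F1)--(F3) hold.

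Finally, $q$ is flat with integral fibres, so every divisor on $I$ not dominating $V$ is a pull-back. Applying the Lefschetz theorem to $V$ and to the general fibre, we see that $\Pic I$ is generated by $q^*{\cal O}_V(1)$ and $p^*H$. Restriction to a fibre of $p$ shows that a class pulled back from $X$ is a multiple of $p^*H$. Thus $\Pic X=\ZZ H$, and Proposition 1 is proved. Q.E.D.\vspace{0.3cm}


\noindent {\bf 4. Propagation of non-canonical singularities.} We now prove Theorem 4. Fix $D\in|eH|$ and assume that $(X,\frac1eD)$ is not canonical. Put $\Delta=\frac1ep^*D$, and write $A(\cdot)$ for log discrepancies with respect to $(I,\Delta)$.

As $\Pic X=\ZZ H$, the coefficients of $\frac1eD$ are at most 1. Take a log resolution on which the strict transforms of the components of $D$ are disjoint. Let $Z\subset X$ be the union of the images of its exceptional divisors with negative discrepancy. Then $Z$ is non-empty and closed, it has codimension at least 2, and the pair is canonical outside $Z$ (see \cite[Corollary 2.32]{KM}).

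Since $p$ is smooth, this resolution pulls back to a resolution of $(I,\Delta)$ with the same properties and the same discrepancies. Therefore

\begin{itemize}
\item[$(*)$] the centre of every exceptional divisor over $I$ with $A<1$ lies in $p^{-1}(Z)$.
\end{itemize}

Let $Z_0$ be an irreducible component of $Z$. By (F1), $S=p^{-1}(Z_0)$ is an irreducible component of $p^{-1}(Z)$. It is the centre of an exceptional divisor $E$ of the pulled back resolution with $A(E)<1$. Set $B_0=q(S)$.

Call a point $o\in I$ {\it regular} if $\Phi_{q(o)}$ is $e$-regular at $o$. Locally on $I$ we can move $o$ to a fixed point of $\PP^m$ and obtain a morphism to ${\cal P}_m$. So by Theorem 3 the regular points form an open subset of $I$. By (F3) this subset meets $S$. Hence a general point of $S$ is regular, and by Lemma 3 the general fibre of $q$ over $B_0$ is integral. By (F2) the morphism $q$ is flat, so $q^{-1}(B_0)$ is irreducible.\vspace{0.1cm}

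{\bf Lemma 5.} {\it We have $B_0\neq B$.}\vspace{0.1cm}

{\bf Proof.} Assume that $B_0=B$ and take a general $b\in B$. The fibre $\Phi=\Phi_b$ is smooth, and our log resolution restricts to a log resolution of $(\Phi,\Delta|_\Phi)$. A component $E_b$ of the restriction of $E$ has log discrepancy $A(E)<1$. Its centre $S_b$ is a component of $S\cap\Phi$, of codimension at least 2 in $\Phi$, and a general point of $S_b$ is regular.

As the pair is not canonical at the generic point of $S_b$, we have $\mult_{S_b}\Delta|_\Phi>1$, see \cite[(3.14.1)]{K97}. We use the following bound of Pukhlikov and Cheltsov (see \cite[Proposition 2.1]{Suz}): on a smooth complete intersection of $c$ hypersurfaces in projective space, a divisor from $|{\cal O}(e)|$ has multiplicity at most $e$ along every subvariety of dimension at least $c$. It follows that $\dim S_b\leq c-1$.

Take a general point $o\in S_b$ and blow up a component of the fibre of $E_b\to S_b$ over $o$. This component is smooth of codimension $1+\dim S_b$ and lies on no other boundary divisor of the resolution. We obtain a divisor over $\Phi$ with centre $o$ and log discrepancy
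$$
A(E)+\dim S_b<c\leq m-r .
$$
This contradicts Lemma 3. Q.E.D.\vspace{0.1cm}

{\bf Lemma 6.} {\it We have $S=q^{-1}(B_0)$.}\vspace{0.1cm}

{\bf Proof.} By Lemma 5 the restriction of $\ord_E$ to $\CC(B)$ is non-trivial. By Abhyankar's inequality its residue field has transcendence degree $\dim B-1$, so it is a divisorial valuation \cite[Lemma 2.45]{KM}. Thus there are a birational morphism $B'\to B$ from a smooth projective variety, a prime divisor $T\subset B'$ with image $B_0$, and an integer $\mu\geq 1$ such that
$$
\ord_E|_{\CC(B)}=\mu\ord_T .
$$
Set $I'=I\times_BB'$, with the projections $\sigma\colon I'\to I$ and $q'\colon I'\to B'$, and let $F=q'^*T$. The scheme $I'$ is locally a complete intersection. The schemes $I'$ and $F$ are flat over $B'$ and $T$ respectively, with integral generic fibres, so both are integral. The morphism $\sigma$ is birational and $\sigma(F)=q^{-1}(B_0)$.

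The centre $S'$ of $E$ on $I'$ maps onto both $S$ and $T$, and $\ord_EF=\mu$. Let $o'$ be a general point of $S'$. Then $o=\sigma(o')$ is regular and $b'=q'(o')$ is a general point of $T$. We identify the fibre of $q'$ over $b'$ with $\Phi=\Phi_{q(o)}$.

Since $F$ is an integral Cartier divisor, we can write
$$
\sigma^*p^*D=D'+\lambda F,
$$
where $D'$ is an effective Cartier divisor not containing $F$. As $b'$ is general and ${\cal O}(F)$ is trivial on $\Phi$, the restriction $D'|_\Phi$ is a well defined member of $|{\cal O}_\Phi(e)|$. By Lemma 3, $\Phi$ is normal at $o$ and $(\Phi,\frac1eD'|_\Phi)$ is lc at $o$. Apply (\ref{ia}) to a system of local parameters of $B'$ at $b'$, the first of which defines $T$. We find that $I'$ is normal at $o'$ and that $(I',F+\frac1eD')$ is lc at $o'$. In particular, the log discrepancy $A'(E)$ of $E$ with respect to this pair is non-negative.

Let $\alpha$ be the coefficient of $T$ in $K_{B'/B}$. The relative dualizing sheaf of $q$ commutes with base change, so $K_{I'/I}=\alpha F$ near $o'$. Hence $A(F)=1+\alpha-\lambda/e$, and near $o'$
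$$
\sigma^*(K_I+\Delta)=K_{I'}+F+\tfrac1eD'-A(F)F .
$$
It follows that
$$
1>A(E)=A'(E)+\mu A(F)\geq\mu A(F),
$$
and so $A(F)<1$.

If $F$ were not exceptional over $I$, this would mean that $q^{-1}(B_0)$ is a component of $p^*D$. That is impossible: every component of $p^*D$ is linearly equivalent to a positive multiple of $p^*H$, and so meets every fibre of $q$. Thus $F$ is exceptional, and by $(*)$
$$
S\subset q^{-1}(B_0)\subset p^{-1}(Z).
$$
The middle set is irreducible and $S$ is a component of $p^{-1}(Z)$. So the first inclusion is an equality. Q.E.D.\vspace{0.1cm}

Call two points of $X$ equivalent if they are joined by a connected chain of subvarieties $p(\Phi_b)$. By Lemma 6, every $p(\Phi_b)$ that meets $Z_0$ is contained in $Z_0$. So $Z_0$ is a union of equivalence classes.

By Campana's quotient theorem (\cite{Cam}, see also \cite[Theorem IV.4.16]{K96}) there are a non-empty open subset $X^0\subset X$ and a proper surjective morphism $X^0\to Q$ whose fibres are equivalence classes. These fibres are complete and have positive dimension. If $\dim Q>0$, then the closure of the preimage of a divisor on $Q$ gives a non-zero effective divisor on $X$ that is disjoint from some fibre. This cannot happen, because every non-zero effective divisor on $X$ is ample. Hence all points of $X$ are equivalent and $Z_0=X$. This contradiction proves Theorem 4. Q.E.D.\vspace{0.3cm}


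\noindent {\bf 5. Passing from very general to general varieties.} It remains to prove Proposition 2. In this section $X$ is a smooth Fano variety of dimension $n$ with $\Pic X=\ZZ K_X$, and $a(E)$ is the discrepancy of a divisor $E$ over $X$.\vspace{0.1cm}

{\bf Definition 3.} A tuple of sections $s_0,\dots,s_n\in H^0(X,-lK_X)$ is {\it special} if the sections are algebraically independent and there is an exceptional divisor $E$ over $X$ with $\ord_Es_i\geq l\,a(E)$ for all $i$.\vspace{0.1cm}

{\bf Lemma 7.} {\it A divisorially canonical variety has no special tuples.}\vspace{0.1cm}

{\bf Proof.} Given a special tuple, number it so that $\ord_Es_0$ is minimal. The $n$ functions $s_i/s_0$ restrict to the $(n-1)$-dimensional variety $E$ and satisfy a polynomial relation there. Homogenizing the relation, we get a non-zero form $R$ of some degree $j\geq 1$ with
$$
\ord_ER(s_0,\dots,s_n)>j\ord_Es_0\geq jl\,a(E).
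$$
The section $R(s_0,\dots,s_n)$ of $-jlK_X$ is non-zero, and its divisor violates divisorial canonicity. Q.E.D.\vspace{0.1cm}

{\bf Lemma 8.} {\it There is an integer $l\geq 1$, depending only on $n$, such that every $X$ which is not birationally superrigid has a special tuple in $H^0(X,-lK_X)$.}\vspace{0.1cm}

{\bf Proof.} By the Noether--Fano inequality there is a mobile system $\Sigma\subset|-eK_X|$ with canonical threshold $\kappa<1/e$. Let $E$ be an exceptional divisor computing $\kappa$. Choose a very ample system $|-jK_X|$ and set
$$
\Gamma=\kappa\Gamma_1+\frac{1-\kappa e}{j}\,\Gamma_2,
$$
where $\Gamma_1$ and $\Gamma_2$ are averages of sufficiently many general members of $\Sigma$ and $|-jK_X|$ respectively. Then $K_X+\Gamma\sim_\QQ0$, the pair $(X,\Gamma)$ is both klt and canonical, and $E$ has discrepancy zero with respect to it.

By \cite[Corollary 1.4.3]{BCHM} there is a projective birational morphism $X^+\to X$, with $X^+$ $\QQ$-factorial, whose only exceptional divisor is $E$. The strict transform $\Gamma^+\sim_\QQ-K_{X^+}$ is movable. It is big, since it contains a positive multiple of the pull-back of $\Gamma_2$. As $(X^+,\Gamma^+)$ is klt, $X^+$ is of Fano type and hence a Mori dream space \cite[Corollary 1.3.2]{BCHM}. So it has a small $\QQ$-factorial modification $X'$ on which $-K_{X'}$ is nef and big.

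Let $\Gamma'$ be the strict transform of $\Gamma^+$. The pair $(X',\Gamma')$ has the same discrepancies as $(X,\Gamma)$, and every divisor exceptional over $X'$ is exceptional over $X$. Therefore $X'$ has canonical singularities.

By Birkar's theorem \cite[Theorem 1.2]{Bir} there is $l=l(n)$ such that $|-lK_{X'}|$ defines a birational map for every projective $n$-fold $X'$ with canonical singularities and $-K_{X'}$ nef and big. Choose $n+1$ algebraically independent sections of $-lK_{X'}$. They form a special tuple, because
$$
H^0(X',-lK_{X'})=H^0(X^+,-lK_{X^+})=\{s\in H^0(X,-lK_X)\,|\,\ord_Es\geq l\,a(E)\}.
$$
Q.E.D.\vspace{0.1cm}

{\bf Proof of Proposition 2.} Take $l$ from Lemma 8. By Kodaira vanishing, the tuples of $n+1$ sections of $-lK$ on the members of the family form a vector bundle over the base. The special tuples form a constructible subset of its total space. Indeed, algebraic independence is an open condition. The existence of $E$ is determined by the numerical data of a log resolution of the base ideal of the tuple, and such resolutions exist simultaneously over the strata of a finite stratification.

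The image of this subset in the base is constructible. By Lemma 7 it misses the very general points, so it is not dense. By Lemma 8, every member of the family outside the closure of this image is birationally superrigid. Q.E.D.

\end{document}
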